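\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage{esint}
\usepackage[colorlinks=true]{hyperref}
\usepackage[a4paper,top=2.3cm,bottom=2.3cm,left=2cm,right=2cm]{geometry}

\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\mathbb G}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\hh}{\mathbb H}
\newcommand{\Sob}{\mathcal S}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Sharp characterizations of Sobolev and BV functions]{Sharp conditions for the characterization of Sobolev and BV functions on Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

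\begin{abstract}
We study which concentrating kernels characterize Sobolev and BV functions on a Carnot group in the sense of Bourgain, Brezis and Mironescu, and we compute the limit of the energies. Our conditions are necessary and sufficient in every non-abelian group for $p>1$, and in a class containing all Heisenberg groups for $p=1$. For BV functions in general groups they hold with the best exponent for each step, and they yield D\'avila's formula in every Carnot group. The main tool is an $L^1$ vertical versus horizontal inequality with the optimal exponent $2k$ in step $k$, which extends the Heisenberg inequalities of Naor and Young.
\end{abstract}
\maketitle

\section{Introduction}
The aim of this paper is to find the sharp form of the characterizations of Sobolev and BV functions on Carnot groups obtained by Serra Cassano and Zambanini \cite{SZ}. Our first result replaces their assumptions on the mollifiers by sharp ones, and their bounds for BV functions by exact limits (Theorem \ref{main}). It rests on a second result, an optimal estimate for the increments of a BV function along the commutator subgroup (Theorem \ref{vertical}).

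Throughout, $\G$ is a Carnot group of step $k\ge2$ with Lie algebra $V_1\oplus\dots\oplus V_k$, and $N$ is a homogeneous norm on $\G$. We identify $V_1$ with $\R^m$ and denote by $\pi:\G\to\R^m$ the horizontal projection. We write $\Sob^p:=W^{1,p}_\G(\G)$ for $1<p<\infty$ and $\Sob^1:=BV_\G(\G)$. The free Carnot group of rank $m$ and step $k$ is $\F_{m,k}$, so that $\F_{2,2}$ is the Heisenberg group $\hh^1$. Following \cite{LNPV}, we call $\G$ \emph{hypergenerated} if every hyperplane of $V_1$ generates a Lie algebra containing $V_2\oplus\dots\oplus V_k$. The Heisenberg groups $\hh^n$ with $n\ge2$ are hypergenerated, while $\hh^1$ is not.

Given Borel functions $\rho_\eps\ge0$, $f\in L^p(\G)$ and $v\in L^p(\G,\R^m)$, we consider
\[
R_{\eps,p}(f,v):=\int_\G\int_\G\frac{|f(x\cdot h)-f(x)-\langle v(x),\pi(h)\rangle|^p}{N(h)^p}\,\rho_\eps(h)\,dh\,dx,
\qquad I^*_{\eps,p}(f):=R_{\eps,p}(f,0).
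\]
The parameter $\eps$ tends to $0$ through an interval or a sequence. In \cite{SZ} the mollifiers are integrable (P1), are functions of $N$ alone (P2), have integral one (P3), and satisfy
\begin{equation}\label{P4}\tag{P4}
\lim_{\eps\to0}\int_{\{N>\delta\}}\rho_\eps(h)\,dh=0\quad\text{for every }\delta>0.
\end{equation}
Under these assumptions, \cite[Theorem 1.1]{SZ} states that $f\in\Sob^p$ if and only if $\limsup_{\eps\to0} I^*_{\eps,p}(f)<\infty$. The same is proved for the energy $I_{\eps,p}$ obtained by replacing $\rho_\eps$ with $|\nabla_\G N|^p\rho_\eps$. The limits are computed there for $f\in W^{1,p}_\G(\G)$, while for BV functions the energies and the Taylor remainder are only estimated. Earlier characterizations are due to Barbieri \cite{Bar} and to Lahti, Pinamonti and Zhou \cite{LPZ}.

More is known in Euclidean spaces. After the work of Bourgain, Brezis and Mironescu \cite{BBM}, the limit for BV functions was found by D\'avila \cite{Dav}, and that of the Taylor remainder by Ponce and Spector \cite{PS}. Non-radial kernels were treated by Ponce \cite{Pon}. Necessary and sufficient conditions on the kernels were given by Davoli, Di Fratta and Pagliari \cite{DDP} for $p=2$ and by Gennaioli and Stefani \cite{GS} for all $p$; in particular, the mass of $\rho_\eps$ must stay locally bounded. In Carnot groups of step two, Garofalo and Tralli \cite{GT} proved a formula of D\'avila type for energies built from the heat kernel.

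In a non-abelian group the mass need not stay bounded. The relevant quantities are the horizontal moments and the dyadic masses,
\[
\Theta_\eps(v):=\int_\G\frac{|\langle v,\pi(h)\rangle|^p}{N(h)^p}\rho_\eps(h)\,dh\quad(v\in\R^m),\qquad
M_{\eps,i}:=\int_{\{2^{-i-1}<N\le2^{-i}\}}\rho_\eps(h)\,dh\quad(i\ge0).
\]
We consider the conditions
\begin{equation}\label{H}\tag{H}
0<\liminf_{\eps\to0}\Theta_\eps(v)\le\limsup_{\eps\to0}\Theta_\eps(v)<\infty\quad\text{for every }v\ne0,
\end{equation}
\begin{equation}\label{M}\tag{M$_\kappa$}
\limsup_{\eps\to0}\big\|(M_{\eps,i})_{i\ge0}\big\|_{\ell^\kappa}<\infty .
\end{equation}
Assumptions (P1)--(P4) imply \eqref{H} and (M$_1$), and \eqref{M} becomes weaker as $\kappa$ grows. We say that $(\rho_\eps)_\eps$ \emph{characterizes} $\Sob^p$ if, for every $f\in L^p(\G)$,
\[
f\in\Sob^p\iff\limsup_{\eps\to0}I^*_{\eps,p}(f)<\infty\iff\liminf_{\eps\to0}I^*_{\eps,p}(f)<\infty .
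\]
When $p=1$ and $\mu$ is a vector measure, $\int\Theta_\eps(\mu)$ stands for $\int\Theta_\eps(d\mu/d|\mu|)\,d|\mu|$.

\begin{theorem}[Sharp characterization of Sobolev and BV functions]\label{main}
Let $1\le p<\infty$, let $\rho_\eps\ge0$ be Borel functions satisfying \eqref{P4}, and set
\[
\kappa:=\begin{cases}
\infty&\text{if }p\ge2,\\
2/(2-p)&\text{if }1<p<2,\\
2&\text{if $p=1$ and $\G$ is hypergenerated},\\
2k/(2k-1)&\text{if $p=1$ and $\G$ is not hypergenerated}.
\end{cases}
\]
\begin{itemize}
\item[(i)] If \eqref{H} and \eqref{M} hold, then $(\rho_\eps)_\eps$ characterizes $\Sob^p$. Moreover, for all $f\in\Sob^p$ and $v\in L^p(\G,\R^m)$,
\begin{equation}\label{limit}
\lim_{\eps\to0}\Big(R_{\eps,p}(f,v)-\int_\G\Theta_\eps(D_\G f-v)\Big)=0 .
\end{equation}
\item[(ii)] Conversely, suppose that $(\rho_\eps)_\eps$ characterizes $\Sob^p$. If $p>1$, or $\G$ is hypergenerated, or $\G=\hh^1$, then \eqref{H} and \eqref{M} hold. In the remaining cases \eqref{H} and {\rm(M$_2$)} hold.
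\item[(iii)] Let $p=1$, and let $\G$ have $\F_{2,k}$ as a quotient. Then for every $\tilde\kappa>\kappa$ there are integrable kernels satisfying \eqref{P4}, \eqref{H} and {\rm(M$_{\tilde\kappa}$)}, and a function $f\in W^{1,1}_\G(\G)$, such that $\limsup_{\eps\to0}I^*_{\eps,1}(f)=\infty$.
\end{itemize}
\end{theorem}

Part (iii) applies to all free groups and to all groups of step two that are not hypergenerated (Remark \ref{steptwo}). So for $p=1$ the exponent $\kappa$ is optimal in every group of step two, and $2k/(2k-1)$ is the best exponent valid in all groups of step $k$. For $p=1$ we do not obtain a necessary and sufficient condition outside the groups listed in (ii), nor the best exponent of each individual group of higher step.

The conclusion is stronger than that of \cite{SZ} already for radial mollifiers.

\begin{corollary}[D\'avila's formula in Carnot groups]\label{davila}
Assume {\rm(P1)--(P4)}, and set
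\[
\Theta(v):=\fint_{\{N<1\}}\frac{|\langle v,\pi(h)\rangle|}{N(h)}\,dh,\qquad
\widetilde\Theta(v):=\fint_{\{N<1\}}\frac{|\langle v,\pi(h)\rangle|}{N(h)}\,|\nabla_\G N(h)|\,dh .
\]
If $f\in BV_\G(\G)$ and $D_\G f=\nabla^{\rm ac}_\G f\,dx+D^s_\G f$, then as $\eps\to0$
\[
I^*_{\eps,1}(f)\to\int_\G\Theta(D_\G f),\qquad I_{\eps,1}(f)\to\int_\G\widetilde\Theta(D_\G f),\qquad
R_{\eps,1}(f,\nabla^{\rm ac}_\G f)\to\int_\G\Theta(D^s_\G f).
\]
If $f\in L^1(\G)\setminus BV_\G(\G)$, then $I^*_{\eps,1}(f)$ and $I_{\eps,1}(f)$ tend to $\infty$.
\end{corollary}

The difficulty in Theorem \ref{main} lies in the increments $\Delta_zf(x):=f(x\cdot z)-f(x)$ with $z\in[\G,\G]$ and $f\in BV_\G(\G)$. For $2\le j\le k$ let $\Sigma_j:=\exp(V_2\oplus\dots\oplus V_j)$, so that $\Sigma_k=[\G,\G]$, and let
\[
\omega_j(f,r):=\frac1r\sup\big\{\|\Delta_zf\|_{L^1(\G)}:\ z\in\Sigma_j,\ N(z)\le r\big\}.
\]

\begin{theorem}[Vertical versus horizontal inequality for BV functions]\label{vertical}
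Let $2\le j\le k$. There is a constant $C=C(\G,N)$ such that
\begin{equation}\label{vvh}
\Big(\int_0^\infty\omega_j(f,r)^q\,\frac{dr}r\Big)^{1/q}\le C\,|D_\G f|(\G)\quad\text{for all }f\in BV_\G(\G)
\end{equation}
holds with $q=2j$. If $\G$ is hypergenerated, it holds with $q=2$. Inequality \eqref{vvh} fails in every group for $1\le q<2$, and it fails for $1\le q<2j$ if $\G$ has $\F_{2,j}$ as a quotient.
\end{theorem}

For Heisenberg groups this is due to Naor and Young, who found the exponent $2$ in $\hh^n$, $n\ge2$ \cite{NY1}, and the exponent $4$ in $\hh^1$ \cite{NY2}, by means of corona decompositions. We do not use their results, and our argument gives a short proof of both. Inequalities of this kind in $L^p$, $p>1$, were proved by Lafforgue and Naor \cite{LN} in the Heisenberg group and by Ryoo \cite{Ryo} in general; the $L^1$ theory in general groups is left conjectural in \cite{Ryo}. The closest result on BV functions in higher step is the recent blow-up and rectifiability theorem of Verzellesi \cite{Ver}. That theorem suggests another route to Corollary \ref{davila}, but its conclusion carries no rate, whereas Theorem \ref{main} needs the rate \eqref{vvh}. Our proofs do not use blow-ups.

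The proof of Theorem \ref{vertical} has two ingredients. The first is a representation of $\|\Delta_zf\|_{L^1}$ as a multiple of $\int\langle\nabla_\G f,\Phi\rangle$, where the bounded field $\Phi$ can be chosen almost orthogonal to any given slowly varying field. The second is an iteration from large to small scales, in which each new field is chosen almost orthogonal to the sum of the previous ones. The sum then stays bounded by Pythagoras' theorem.

Several of the ideas have precedents. Building a bounded field by orthogonal corrections goes back to Uchiyama \cite{Uch}; see also Bourgain and Brezis \cite{BB} on bounded solutions of divergence equations. Anisotropic balls obtained from automorphisms of a free group are used in \cite{NY2} and \cite{Ver}. Our examples for the optimality superpose elongated bumps at many scales, as do the surfaces constructed in \cite{NY2}.

Section 2 fixes the notation and introduces the anisotropic norms. Section 3 contains the proof of Theorem \ref{vertical}. In Section 4 we prove Theorem \ref{main} and Corollary \ref{davila}, and we deduce a lower bound for the distortion of embeddings into $L^1$.

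\section{Preliminaries}
\subsection{Carnot groups}
We refer to \cite[Section 2]{SZ} for the basic definitions. We use exponential coordinates, in which Lebesgue measure is left and right invariant. The dilations are $\delta_r$ and the homogeneous dimension is $Q$. The velocity $\dot\gamma$ of a horizontal curve is regarded as a vector of $\R^m$. We denote by $\|\cdot\|_c$ the Carnot--Carath\'eodory norm, and by $B_c(r)$ and $B(r)$ the open balls centred at $0$ for $\|\cdot\|_c$ and $N$. Both $\|h\|_c$ and $N(h)$ are comparable to $\max_l|h_l|^{1/l}$, where $h_l$ is the component of $h$ in $V_l$. A \emph{quotient} of $\G$ is the image of a surjective homomorphism commuting with dilations.

We write $\|\cdot\|_p$ for the $L^p$ norm, and $\|\mu\|_1$ for the total variation of a measure. The norm $|A|$ of a matrix is its operator norm. For $f\in\Sob^p$ we have (see the proof of the bounds for $I^*_{\eps,p}$ in \cite[Section 3]{SZ})
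\begin{equation}\label{transl}
\|\Delta_hf\|_p\le\|h\|_c\,\|D_\G f\|_p .
\end{equation}
Smooth functions are dense in $W^{1,p}_\G(\G)$, and every $f\in BV_\G(\G)$ is the $L^1$ limit of smooth functions $f_n$ with $\|\nabla_\G f_n\|_1\to\|D_\G f\|_1$ \cite{FSSC}. The letters $c,C$ denote positive constants which may change from line to line.

\begin{remark}\label{steptwo}
A group of step two that is not hypergenerated has $\hh^1$ as a quotient. Indeed, there are a unit vector $e$ and a nonzero functional $\lambda$ on $V_2$ vanishing on $[e^\perp,e^\perp]$. Hence $\lambda([u,u'])=\langle e,u\rangle\langle e',u'\rangle-\langle e',u\rangle\langle e,u'\rangle$ for some nonzero $e'\in e^\perp$. The quotient map is $(u,Z)\mapsto(\langle e,u\rangle,\langle e',u\rangle,\lambda(Z))$.
\end{remark}

\subsection{Anisotropic norms on Carnot groups}
For $\xi,u\in\R^m$ we set
\[
A_\xi:=(I+\xi\otimes\xi)^{-1/2},\qquad |u|_\xi:=|A_\xi^{-1}u|=\big(|u|^2+\langle\xi,u\rangle^2\big)^{1/2}.
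\]
Let $\|g\|_\xi$ be the minimum of $\int|\dot\gamma|_\xi$ over the horizontal curves from $0$ to $g\in\G$. Motion in the direction of $\xi$ is thus expensive when $|\xi|$ is large. For $t>0$ we have
\begin{equation}\label{compare}
\|g\|_{\xi'}\le(1+|\xi-\xi'|)\,\|g\|_\xi,\qquad\|g\|_{t\xi}\le\max\{1,t\}\,\|g\|_\xi,
\end{equation}
because the same inequalities hold for $|\cdot|_\xi$.

Let $\F:=\F_{m,k}$. Every linear map of $\R^m$ extends uniquely to a homomorphism $\F\to\G$ commuting with dilations. Let $P_\xi$ be the extension of $A_\xi$. By lifting horizontal curves and by the chain rule,
\begin{equation}\label{lift}
\|g\|_\xi=\min\{\|w\|_c:P_\xi w=g\},\qquad
\nabla_\F\big[f(x\cdot P_\xi(\cdot))\big](w)=A_\xi\nabla_\G f(x\cdot P_\xi w).
\end{equation}
Likewise, an invertible matrix $A$ extends to an automorphism of $\F$, which we still denote by $A$. It satisfies $\|Aw\|_c\le|A|\,\|w\|_c$.

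\begin{lemma}\label{cost}
There is $C=C(\G,N)$ such that, for all $\xi\in\R^m$:
\begin{itemize}
\item[(i)] $\|z\|_\xi\le C(1+|\xi|)^{1-1/j}N(z)$ for $z\in\Sigma_j$;
\item[(ii)] $\|z\|_\xi\le CN(z)$ for $z\in[\G,\G]$, if $\G$ is hypergenerated.
\end{itemize}
\end{lemma}
\begin{proof}
Write $\xi=|\xi|e$ with $|e|=1$, and let $W_l$ be the $l$-th layer of $\F$.

(i) Using a right inverse of $P_0$ on each layer, write $z=P_0w$ with $w=w_2+\dots+w_j$, $w_l\in W_l$ and $|w_l|\le CN(z)^l$. Since $P_0=P_\xi A_\xi^{-1}$, we have $\|z\|_\xi\le\|A_\xi^{-1}w\|_c$. Realize $W_l$ as the space of Lie elements in $(\R^m)^{\otimes l}$, on which $A_\xi^{-1}$ acts by its $l$-th tensor power. For $l\ge2$ the space $W_l$ is orthogonal to $e^{\otimes l}$. On the orthogonal complement of $e^{\otimes l}$ all eigenvalues of the tensor power are at most $(1+|\xi|)^{l-1}$. Hence
\[
\|A_\xi^{-1}w\|_c\le C\max_{2\le l\le j}(1+|\xi|)^{(l-1)/l}N(z).
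\]

(ii) Let $\Pi_e:\F\to\G$ extend the orthogonal projection onto $e^\perp$. By assumption it maps $W_l$ onto $V_l$ for $l\ge2$. These surjections depend continuously on $e$ in the unit sphere, so they have uniformly bounded right inverses. Thus $z=\Pi_ew$ with $\|w\|_c\le CN(z)$. The image of a geodesic from $0$ to $w$ has velocity in $e^\perp$, where $|\cdot|_\xi=|\cdot|$. Hence $\|z\|_\xi\le\|w\|_c$.
\end{proof}

\subsection{Slowly varying sequences}
We call a finite sequence of positive numbers $t_1,\dots,t_n$ \emph{admissible} if
\[
t_1\ge\frac14,\qquad\frac12\le\frac{t_{i+1}}{t_i}\le2,\qquad\sum_it_i^2\le1 .
\]
The next lemma is the usual device of frequency envelopes \cite{Tao}.

\begin{lemma}\label{envelope}
If $s_1,\dots,s_n\ge0$ and $\sum s_i^2\le1$, there is an admissible sequence with $t_i\ge s_i/2$. Consequently, if $0<\beta<2$, $a_i\ge0$ and $\sum t_i^\beta a_i\le K$ for all admissible sequences, then $\|a\|_{\ell^{2/(2-\beta)}}\le4K$.
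\end{lemma}
\begin{proof}
Put $s_0:=1$ and $t_i:=\frac12\max_{0\le l\le n}2^{-|i-l|}s_l$. Then $\sum t_i^2\le\frac14\cdot\frac53\cdot2<1$, and the other properties are clear. The second assertion follows from the duality between $\ell^{2/\beta}$ and $\ell^{2/(2-\beta)}$.
\end{proof}

\section{Estimates for the vertical increments}
We begin by writing an increment on the free group as an integral of the horizontal gradient against a kernel with some regularity.

\begin{lemma}[Representation formula]\label{kernel}
For every $w\in\F$ with $\|w\|_c\le1$ there is $J_w\in L^1(\F,\R^m)$, vanishing outside $B_c(5)$, such that
\begin{equation}\label{repr}
f(w)-f(0)=\int_\F\langle\nabla_\F f,J_w\rangle\quad\text{for all }f\in C^\infty(\F).
\end{equation}
Moreover, with $C$ depending only on $\F$,
\begin{equation}\label{modulus}
\|J_w\|_1\le C,\qquad\|J_w(\cdot\,g)-J_w\|_1+\|J_w(g\,\cdot)-J_w\|_1\le C\|g\|_c^{1/k}\quad\text{for all }g\in\F.
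\end{equation}
\end{lemma}
\begin{proof}
Choose measurably constant speed geodesics $\gamma_h:[0,1]\to\F$ from $0$ to $h$. For smooth probability densities $\phi,\psi$ supported in $B_c(2)$, put
\[
J[\phi,\psi](y):=\int_\F\int_0^1\dot\gamma_h(t)\,\phi\big(y\gamma_h(t)^{-1}\big)\,\psi\big(y\gamma_h(t)^{-1}h\big)\,dt\,dh .
\]
This field is supported in $B_c(4)$, and its $C^1$ norm is controlled by those of $\phi$ and $\psi$. Integrating along $x\gamma_h$ and substituting $y=x\gamma_h(t)$, we get
\[
\int f\psi-\int f\phi=\iint\big(f(xh)-f(x)\big)\phi(x)\psi(xh)\,dx\,dh=\int\langle\nabla_\F f,J[\phi,\psi]\rangle .
\]
For a function $U$ on $\F$ write $U_l:=2^{lQ_\F}U\circ\delta_{2^l}$, where $Q_\F$ is the homogeneous dimension of $\F$. Fix $\phi$ supported in $B_c(1)$ and let $H:=J[\phi_1,\phi]$. By scaling, $\int f\phi_l-\int f\phi_{l+1}=2^{-l}\int\langle\nabla_\F f,H_l\rangle$. Hence $K:=\sum_{l\ge0}2^{-l}H_l$ satisfies $\int f\phi-f(0)=\int\langle\nabla_\F f,K\rangle$. Therefore
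\[
J_w:=K+J[\phi,\phi(w^{-1}\cdot)]-K(w^{-1}\cdot)
\]
satisfies \eqref{repr}, vanishes outside $B_c(5)$ and is bounded in $L^1$.

It remains to prove the second bound in \eqref{modulus} for $\|g\|_c\le1$. If $U\in C^1_c(B_c(5))$, integration along the one-parameter subgroup through $g$ gives
\[
\|U(\cdot\,g)-U\|_1+\|U(g\,\cdot)-U\|_1\le C\|g\|_c\,\|\nabla U\|_1,
\]
where $\nabla$ is the Euclidean gradient. For $U=H_l$ and $U=H_l(w^{-1}\cdot)$ we have $\|U\|_1\le C$ and $\|\nabla U\|_1\le C2^{lk}$. Since $k\ge2$, we obtain the bound $C\sum_{l\ge0}2^{-l}\min\{1,2^{lk}\|g\|_c\}\le C\|g\|_c^{1/k}$.
\end{proof}

We now transport this formula to $\G$ by a homomorphism that depends on the point. The constant in the next lemma is independent of the size of $\xi$.

\begin{lemma}\label{onescale}
There is $C_0=C_0(m,k)$ with the following property. Let $b>0$ and $z\in\G$, and let $\xi:\G\to\R^m$ be a bounded Borel map such that, for all $x\in\G$,
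\begin{gather}
\|z\|_{\xi(x)}\le b/2,\label{reach}\\
|\xi(x\cdot g)-\xi(x)|\le1\quad\text{whenever }\|g\|_{\xi(x)}\le10\,b.\label{slow}
\end{gather}
Then for every Borel function $\lambda:\G\to[-1,1]$ there is $\Phi:\G\to\R^m$ such that
\begin{itemize}
\item[(a)] $\int_\G\lambda\,\Delta_zf=b\int_\G\langle\nabla_\G f,\Phi\rangle$ for all $f\in C^\infty(\G)\cap W^{1,1}_\G(\G)$;
\item[(b)] $|\Phi(y)|_{\xi(y)}\le C_0$ for all $y\in\G$;
\item[(c)] $|\Phi(y\cdot g)-\Phi(y)|\le C_0\big(\|g\|_{\xi(y)}/b\big)^{1/k}$ for all $y,g\in\G$.
\end{itemize}
\end{lemma}
\begin{proof}
After a dilation we may assume $b=1$. Rounding $\xi$ to the lattice $m^{-1/2}\Z^m$, we partition $\G$ into finitely many nonempty Borel sets $E_\zeta$, indexed by lattice points $\zeta$, with $|\xi-\zeta|\le1$ on $E_\zeta$. By \eqref{compare} and \eqref{reach} we have $\|z\|_\zeta\le1$, so $z=P_\zeta w_\zeta$ with $\|w_\zeta\|_c\le1$. Let $J^\zeta:=J_{w_\zeta}$. By \eqref{lift} and \eqref{repr},
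\[
\Delta_zf(x)=\int_\F\big\langle\nabla_\G f(x\cdot P_\zeta w),A_\zeta J^\zeta(w)\big\rangle\,dw .
\]
Multiply by $\lambda_\zeta:=\lambda\chi_{E_\zeta}$, integrate in $x$ and substitute $y=x\cdot P_\zeta w$. This gives (a) with
\[
\Phi:=\sum_\zeta\Phi_\zeta,\qquad\Phi_\zeta(y):=\int_\F\lambda_\zeta\big(y\cdot(P_\zeta w)^{-1}\big)\,A_\zeta J^\zeta(w)\,dw .
\]

Suppose $\Phi_\zeta(y)\ne0$. Then $y=x\cdot P_\zeta w$ for some $x\in E_\zeta$ and $w\in B_c(5)$. Since $\|P_\zeta w\|_{\xi(x)}\le2\|P_\zeta w\|_\zeta\le10$, assumption \eqref{slow} applies. We conclude that
\begin{equation}\label{overlap}
\Phi_\zeta(y)\ne0\ \Longrightarrow\ |\xi(y)-\zeta|\le2 .
\end{equation}
So the number of nonzero terms at $y$ is bounded in terms of $m$. Each of them satisfies $|\Phi_\zeta(y)|_{\xi(y)}\le3|\Phi_\zeta(y)|_\zeta\le3\|J^\zeta\|_1$. This proves (b).

By (b), it suffices to prove (c) when $\|g\|_{\xi(y)}\le1$. Then, by \eqref{slow} and \eqref{overlap}, only the lattice points with $|\zeta-\xi(y)|\le3$ contribute at $y$ or at $y\cdot g$. For such a $\zeta$ write $g=P_\zeta g'$ with $\|g'\|_c=\|g\|_\zeta\le4\|g\|_{\xi(y)}$. The substitution $w\mapsto wg'$ gives
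\[
\Phi_\zeta(y\cdot g)=\int_\F\lambda_\zeta\big(y\cdot(P_\zeta w)^{-1}\big)\,A_\zeta J^\zeta(wg')\,dw .
\]
Since $|A_\zeta|\le1$, estimate \eqref{modulus} yields $|\Phi_\zeta(y\cdot g)-\Phi_\zeta(y)|\le C\|g'\|_c^{1/k}$. Summing over $\zeta$ proves (c).
\end{proof}

The next proposition is the central step.

\begin{proposition}\label{iteration}
Let $0\le\alpha<1$, and let $\Sigma\subset\G$ be a set such that $\|z\|_\xi\le C_1(1+|\xi|)^\alpha N(z)$ for all $z\in\Sigma$ and $\xi\in\R^m$. Put $q:=2/(1-\alpha)$. If $z_i\in\Sigma$ and $N(z_i)\le2^{-i}$ for $i\in\Z$, then
\[
\Big(\sum_{i\in\Z}\big(2^i\|\Delta_{z_i}f\|_1\big)^q\Big)^{1/q}\le C(m,k)\,C_1\,|D_\G f|(\G)\quad\text{for all }f\in BV_\G(\G).
\]
\end{proposition}
\begin{proof}
Let $\Lambda:=1+C_0$. Fix an integer $L=L(m,k)$ so large that $\theta:=2^{2-L}\Lambda$ satisfies
\begin{equation}\label{theta}
10\,C_0\sum_{d\ge1}\big(2\theta^{1/k}\big)^d\le1 .
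\end{equation}
It suffices to bound finite sums over one residue class modulo $L$, and by approximation we may assume $f\in C^\infty(\G)\cap W^{1,1}_\G(\G)$. After relabelling we have points $z_1,\dots,z_n\in\Sigma$ with $N(z_i)\le r_i:=2^{-Li}r_0$. By Lemma \ref{envelope} with $\beta=1+\alpha$, we only need to prove that
\begin{equation}\label{goal}
\sum_{i=1}^nt_i^{1+\alpha}\,\frac{\|\Delta_{z_i}f\|_1}{r_i}\le2C_1\Lambda(1+\Lambda)\,\|\nabla_\G f\|_1
\end{equation}
for every admissible sequence. Set $b_i:=2C_1(1+\Lambda)\,t_i^{-\alpha}r_i$, and note that $b_{i+1}\le2^{1-L}b_i$.

We define fields $\nu_i,\xi_i,\Phi_i:\G\to\R^m$ recursively by
\[
\nu_1:=0,\qquad\xi_i:=\nu_i/t_i,\qquad\nu_{i+1}:=\nu_i+t_i\Phi_i .
\]
Here $\Phi_i$ is given by Lemma \ref{onescale} with the data $b_i$, $z_i$, $\xi_i$ and $\lambda=\operatorname{sgn}\Delta_{z_i}f$. Assuming that $\Phi_l$ has been constructed for $l<i$, we check that the lemma applies at step $i$.

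\smallskip\noindent\textbf{Step 1}: \textit{$\nu_i$ is bounded and \eqref{reach} holds.}
By (b) we have $|\Phi_l|\le C_0$ and $|\langle\xi_l,\Phi_l\rangle|\le C_0$ for $l<i$. Hence, at every point,
\[
|\nu_{l+1}|^2=|\nu_l|^2+2t_l^2\langle\xi_l,\Phi_l\rangle+t_l^2|\Phi_l|^2\le|\nu_l|^2+\Lambda^2t_l^2 .
\]
Since $\sum t_l^2\le1$, we get $|\nu_i|\le\Lambda$. It follows that $\|z_i\|_{\xi_i(x)}\le C_1(1+\Lambda/t_i)^\alpha r_i\le b_i/2$.

\smallskip\noindent\textbf{Step 2}: \textit{\eqref{slow} holds.}
For $l<i$ we have $\xi_l+\Phi_l=(t_{l+1}/t_l)\,\xi_{l+1}$. So \eqref{compare} gives $\|g\|_{\xi_l(x)}\le2\Lambda\|g\|_{\xi_{l+1}(x)}$, and therefore
\[
\frac{\|g\|_{\xi_l(x)}}{b_l}\le\theta\,\frac{\|g\|_{\xi_{l+1}(x)}}{b_{l+1}} .
\]
If $\|g\|_{\xi_i(x)}\le10b_i$, then $\|g\|_{\xi_l(x)}/b_l\le10\,\theta^{i-l}$. By (c) and \eqref{theta},
\[
|\xi_i(x\cdot g)-\xi_i(x)|\le\sum_{l<i}\frac{t_l}{t_i}\,|\Phi_l(x\cdot g)-\Phi_l(x)|\le\sum_{l<i}2^{i-l}C_0\big(10\,\theta^{i-l}\big)^{1/k}\le1 .
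\]

\smallskip\noindent\textbf{Step 3}: \textit{Conclusion.}
The construction can thus be carried out up to $i=n$, and the computation of Step 1 gives $|\nu_{n+1}|\le\Lambda$. By (a),
\[
\sum_{i=1}^n\frac{t_i}{b_i}\|\Delta_{z_i}f\|_1=\sum_{i=1}^nt_i\int_\G\langle\nabla_\G f,\Phi_i\rangle=\int_\G\langle\nabla_\G f,\nu_{n+1}\rangle\le\Lambda\|\nabla_\G f\|_1 .
\]
This is \eqref{goal}.
\end{proof}

For $p>1$ we need a variant of the inequalities of \cite{LN,Ryo} in which the direction may depend on the scale. It follows from Lemma \ref{kernel} and the standard theory of singular integrals.

\begin{proposition}\label{pbig}
Let $1<p<\infty$ and $q:=\max\{p,2\}$. If $z_i\in[\G,\G]$ and $\|z_i\|_c\le2^{-i}$ for $i\in\Z$, then
\[
\Big(\sum_{i\in\Z}\big(2^i\|\Delta_{z_i}f\|_p\big)^q\Big)^{1/q}\le C(\G,p)\,\|\nabla_\G f\|_p\quad\text{for all }f\in W^{1,p}_\G(\G).
\]
\end{proposition}
\begin{proof}
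We may assume that $f$ is smooth and that the sum is finite. Write $\delta_{2^i}z_i=P_0w_i$ with $\|w_i\|_c\le1$. Testing \eqref{repr} with the horizontal coordinates gives $\int J_{w_i}=\pi(w_i)=0$. Let $K_i\in L^1(\G,\R^m)$ be the density of the push-forward of $J_{w_i}\,dw$ under $\delta_{2^{-i}}P_0$. Then
\[
2^i\Delta_{z_i}f=T_i\nabla_\G f,\qquad\text{where }T_iF(x):=\int_\G\langle F(x\cdot y),K_i(y)\rangle\,dy .
\]
The kernel $K_i$ has mean zero and vanishes outside $B_c(5\cdot2^{-i})$. By \eqref{modulus} and \eqref{lift},
\[
\|K_i\|_1\le C,\qquad\|K_i(\cdot\,g)-K_i\|_1+\|K_i(g\,\cdot)-K_i\|_1\le C(2^i\|g\|_c)^{1/k}.
\]
Using the cancellation of the kernel at the smaller scale and the regularity of the other one, we see that $T_iT_l^*$ and $T_i^*T_l$ have norm at most $C2^{-|i-l|/k}$ on $L^2$. By the Cotlar--Stein lemma, $\sum\pm T_i$ is bounded on $L^2$, uniformly in the signs. Its kernel $K$ satisfies H\"ormander's condition on both sides:
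\[
\int_{\{\|y\|_c\ge2\|g\|_c\}}\big(|K(yg)-K(y)|+|K(gy)-K(y)|\big)\,dy\le C\sum_{i:\,2^i\|g\|_c\le5}(2^i\|g\|_c)^{1/k}\le C .
\]
By the Calder\'on--Zygmund theorem, $\sum\pm T_i$ is uniformly bounded on $L^p$ (see \cite[Chapters I and VII]{Ste} for both results). The inequalities of Minkowski and Khintchine now give
$(\sum\|T_iF\|_p^q)^{1/q}\le\|(\sum|T_iF|^2)^{1/2}\|_p\le C\|F\|_p$.
\end{proof}

We turn to the test functions which show that these estimates are optimal. Below, $\sigma_i$ are independent uniform random signs and $\E$ is the expectation. A \emph{random function} is a function depending on finitely many of the $\sigma_i$.

\begin{lemma}\label{roundbumps}
Let $1\le p<\infty$, and let $s_0,\dots,s_n\ge0$ satisfy $\sum s_i^2\le1$. There is a random $f\in C^\infty_c(\G)$ such that
\[
\E\|f\|^p_{W^{1,p}_\G}\le C,\qquad\E\|\Delta_hf\|_p^p\ge c\,s_i^p\,2^{-ip}\quad\text{whenever }2^{-i-1}<N(h)\le2^{-i},\ 0\le i\le n.
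\]
The constants depend only on $\G$, $N$ and $p$.
\end{lemma}
\begin{proof}
Fix a nonzero $\psi\in C^\infty_c(B(1/4))$. Let $Y_i$ be a maximal $2^{1-i}$-separated subset of $B(1)$, and put $\phi_i(x):=2^{-i}\sum_{y\in Y_i}\psi(\delta_{2^i}(y^{-1}x))$. Then $\phi_i$ is supported in $B(2)$, $|\phi_i|+|\nabla_\G\phi_i|\le C$ and $\|\phi_i\|_p\ge c2^{-i}$. If $2^{-i-1}<N(h)\le2^{-i}$ and $\phi_i(x)\ne0$, then $\phi_i(x\cdot h)=0$ by the triangle inequality. Hence $\|\Delta_h\phi_i\|_p\ge c2^{-i}$. Take $f:=\sum\sigma_is_i\phi_i$. The first bound is Khintchine's inequality. The second is Jensen's inequality, since $\E[\sigma_if]=s_i\phi_i$.
\end{proof}

In a free group one can do better, by stretching each bump along the level sets of the function already built.

\begin{proposition}\label{longbumps}
Let $j\ge2$, and let $\G$ have $\F_{2,j}$ as a quotient. There are nonzero points $z_1,\dots,z_d\in\exp V_j$, an integer $L\ge1$ and constants $c,C>0$ with the following property. Let $t_1,\dots,t_n$ be admissible, let $0<r_0\le1$, and put $r_i:=2^{-Li}r_0$. Then there is a random $f\in C_c^\infty(\G)$ such that
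\[
\E\|f\|_{W^{1,1}_\G}\le C,\qquad\E\sum_{l=1}^d\|\Delta_{\delta_rz_l}f\|_1\ge c\,t_i^{1/j}r_i\quad\text{whenever }\frac{r_i}4\le r\le2r_i,\ 1\le i\le n.
\]
If $\G=\F_{2,j}$, the $z_l$ may be the exponentials of any basis of $V_j$.
\end{proposition}
\begin{proof}
In Steps 1--3 we assume $\G=\F_{2,j}$, and we let the $z_l$ come from a basis of $V_j$.

\smallskip\noindent\textbf{Step 1}: \textit{The shapes.}
For $F\in\R^2\setminus\{0\}$ and $0<t\le1$, let $S_{F,t}$ be the symmetric matrix with eigenvalue $t$ on $F$ and eigenvalue $1$ on $F^\perp$. We say that $F'$ is \emph{$t$-close} to $F$ if $|S_{F,t}(F'-F)|\le t|F|/2$. In this case $|F'-F|\le|F|/2$, and the sine of the angle between $F$ and $F'$ is at most $t$. Hence $|S_{F,t}^{-1}-S_{F',t}^{-1}|\le1$, and so
\begin{equation}\label{close}
\tfrac12|F|\le|F'|\le\tfrac32|F|,\qquad|S_{F,t}^{-1}S_{F',t}|\le2,\qquad|S_{F',t}^{-1}S_{F,t}|\le2 .
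\end{equation}
As in Lemma \ref{cost}, the automorphism $S_{F,t}^{-1}$ has norm at most $t^{1-j}$ on $V_j$. Equality holds, because $(\operatorname{ad}F)^{j-1}u$ is an eigenvector with this eigenvalue when $0\ne u\perp F$. So $\max_l\|S_{F,t}^{-1}z_l\|_c$ is comparable to $t^{1/j-1}$, uniformly in $F$ and $t$. We can therefore fix $C_2$ and $c_0>0$ such that $b_i:=C_2\,t_i^{1/j-1}r_i$ satisfies
\begin{equation}\label{shift}
2c_0\le\max_l\big\|(b_iS_{F,t_i})^{-1}\delta_rz_l\big\|_c\le\frac12\quad\text{for all $F\neq0$ and }\frac{r_i}4\le r\le2r_i .
\end{equation}
Fix $L$ with $2^L\ge\max\{4C_2,256\}$. Then $b_1\le1$ and $b_{i+1}\le b_i/128$. Write $\nabla^2_\G\phi$ for the matrix $(X_aX_{a'}\phi)_{a,a'}$ of horizontal second derivatives. Composing $\phi$ with a left translation and an automorphism $B$ transforms this matrix into $B^T(\nabla_\G^2\phi)B$. Finally, fix a nonzero $\psi\in C_c^\infty(B_c(c_0))$ with $|\nabla_\G\psi|\le1/100$ and $|\nabla^2_\G\psi|\le1/100$.

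\smallskip\noindent\textbf{Step 2}: \textit{The recursion.}
We construct smooth functions $f_1(x):=x_1$ and $f_{i+1}:=f_i+\sigma_i\phi_i$, where $\phi_i$ depends only on $\sigma_1,\dots,\sigma_{i-1}$ and $F_i:=\nabla_\G f_i$ never vanishes. Given $f_i$, set
\[
A_i(x):=b_iS_{F_i(x),t_i},\qquad U_x:=x\cdot A_i(x)B_c(1),\qquad
[\phi]_{i,x}(w):=\frac{\phi(x\cdot A_i(x)w)}{b_it_i|F_i(x)|}
\]
for any function $\phi$. The inductive hypothesis, which is trivial for $i=1$, is
\begin{equation}\label{hess}
\big|\nabla^2_\G[f_i]_{i,x}\big|\le\tfrac12\quad\text{on $B_c(1)$, for every }x\in\G.
\end{equation}
Integrating \eqref{hess} along geodesics shows that $F_i(x')$ is $t_i$-close to $F_i(x)$ for all $x'\in U_x$. Applying \eqref{close} at a common point, we obtain
\begin{equation}\label{neigh}
U_x\cap U_y\ne\emptyset\ \Longrightarrow\ |A_i(y)^{-1}A_i(x)|\le4,\quad\frac13\le\frac{|F_i(y)|}{|F_i(x)|}\le3,\quad x\in y\cdot A_i(y)B_c(5).
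\end{equation}
Choose a maximal set $Y\subset B_c(1)$ such that the sets $U_y$, $y\in Y$, are disjoint. It is finite, since these sets lie in $B_c(2)$ and have equal measure. Define $\phi_i\in C^\infty_c(B_c(2))$ by
\[
\phi_i(y\cdot A_i(y)w):=b_it_i|F_i(y)|\,\psi(w)\quad\text{for }y\in Y,\ w\in B_c(1),
\]
and $\phi_i:=0$ elsewhere. By maximality and \eqref{neigh}, $\int_{B_c(1)}|F_i|\le3\cdot5^Q\sum_{y\in Y}|F_i(y)|\,|U_y|$. Hence
\begin{equation}\label{mass}
\|\phi_i\|_1\ge c\,b_it_i\int_{B_c(1)}|F_i| .
\end{equation}

Near each point of $B_c(1)$, the function $[\phi_i]_{i,x}$ is either zero or of the form $w\mapsto a\,\psi(w_0\cdot Bw)$, with $0<a\le3$ and $|B|\le4$ by \eqref{neigh}. So its first and second horizontal derivatives have norm at most $1/2$ on $B_c(1)$. The bound on the first derivatives at $w=0$ says that $F_{i+1}(x)$ is $t_i$-close to $F_i(x)$; in particular $F_{i+1}(x)\neq0$. With $\tau:=b_{i+1}/b_i$, it follows from \eqref{close} and admissibility that
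\[
[f_{i+1}]_{i+1,x}(w)=a'\,[f_i+\sigma_i\phi_i]_{i,x}(B'w),\qquad0<a'\le4/\tau,\quad|B'|\le4\tau,
\]
where $B':=A_i(x)^{-1}A_{i+1}(x)$. The second derivatives of this function are bounded on $B_c(1)$ by $64\tau\le1/2$. This proves \eqref{hess} for $i+1$.

\smallskip\noindent\textbf{Step 3}: \textit{The estimates.}
Let $f:=f_{n+1}-f_1=\sum\sigma_i\phi_i$. Denote by $D'$ and $D''$ the scalar components of $\nabla_\G\phi_i(x)$ along $F_i(x)$ and orthogonal to it. By closeness, $|D'|\le|F_i|/2$ and $|D''|\le t_i|F_i|/2$. Hence
\[
|F_{i+1}|\le|F_i|+\sigma_iD'+\frac{|D''|^2}{2(|F_i|+\sigma_iD')}\le(1+t_i^2)|F_i|+\sigma_iD' .
\]
Thus $\E|F_{n+1}(x)|\le\prod(1+t_i^2)\le3$. Since $f$ is supported in $B_c(2)$, this gives $\E\|\nabla_\G f\|_1\le C$. Moreover $\|f\|_1\le2\|\nabla_\G f\|_1$, by \eqref{transl} with $\|h\|_c=4$.

Let $r_i/4\le r\le2r_i$ and $\phi_i(x)\ne0$, say $x\in U_y$. By \eqref{shift}, for some $l$ the point $x\cdot\delta_rz_l$ lies in $U_y$ but outside $y\cdot A_i(y)B_c(c_0)$, so $\phi_i$ vanishes there. Hence $\sum_l|\Delta_{\delta_rz_l}\phi_i|\ge|\phi_i|$. We also have $\phi_i=\E[\sigma_if\mid\sigma_1,\dots,\sigma_{i-1}]$ and $\E|F_i|\ge|\E F_i|=1$. By Jensen's inequality and \eqref{mass},
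\[
\E\sum_l\|\Delta_{\delta_rz_l}f\|_1\ge\E\|\phi_i\|_1\ge c\,b_it_i=c\,C_2\,t_i^{1/j}r_i .
\]

\smallskip\noindent\textbf{Step 4}: \textit{The general case.}
Let $P:\G\to\F_{2,j}$ be a quotient map, and choose $\tilde z_l\in\exp V_j$ with $P\tilde z_l=z_l$. The functions $\Delta_{\delta_rz_l}f$ with $r\le1$ are supported in a fixed ball $B_0$. Since $P$ is a linear surjection in exponential coordinates, there is a bounded set $O\subset\G$ such that $\int_O\phi\circ P\ge c\int_{B_0}\phi$ for all $\phi\ge0$. Fix $\chi\in C^\infty_c(\G)$ equal to $1$ on $O$ and on the sets $O\cdot\delta_r\tilde z_l$, $r\le1$. Then $\chi\,(f\circ P)$ has the required properties with respect to the points $\tilde z_l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vertical}]
Since $r\,\omega_j(f,r)$ is nondecreasing in $r$, the left-hand side of \eqref{vvh} is comparable to the $\ell^q$ norm of $(\omega_j(f,2^{-i}))_{i\in\Z}$. The upper bounds therefore follow from Lemma \ref{cost} and Proposition \ref{iteration}, with $\alpha=1-1/j$ and $\alpha=0$ respectively.

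Conversely, suppose that \eqref{vvh} holds for some $q\ge1$. By H\"older's inequality, the sum of $\omega_j(f,r)$ over $n$ distinct dyadic scales is at most $Cn^{1-1/q}\|\nabla_\G f\|_1$. Lemma \ref{roundbumps} with $p=1$, $s_0=0$ and $s_1=\dots=s_n=n^{-1/2}$ gives $n^{1/2}\le Cn^{1-1/q}$. Hence $q\ge2$.

If $\G$ has $\F_{2,j}$ as a quotient, apply Proposition \ref{longbumps} to an admissible sequence with $t_i\ge\frac12n^{-1/2}$. For any $r_0\le1$, a suitable realization of $f$ gives after normalization a function $g_n\in C_c^\infty(\G)$ with
\begin{equation}\label{extremal}
\|g_n\|_{W^{1,1}_\G}=1,\qquad\sum_{i=1}^n\sum_{l=1}^d\frac{\|\Delta_{\delta_{r_i}z_l}g_n\|_1}{r_i}\ge c\,n^{1-1/(2j)} .
\end{equation}
Letting $n\to\infty$, we conclude that $q\ge2j$.
\end{proof}

\section{Characterizations via nonlocal energies and some consequences}
In this section the functions $\rho_\eps\ge0$ satisfy \eqref{P4}. We first treat the horizontal increments, which behave as in the Euclidean case.

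\begin{lemma}\label{horizontal}
Let $f\in\Sob^p$, $v\in L^p(\G,\R^m)$ and $\mu:=D_\G f-v$. Then, as $u\to0$ in $V_1$,
\[
\|\Delta_{\exp u}f-\langle v,u\rangle\|_p=\|\langle\mu,u\rangle\|_p+o(|u|).
\]
\end{lemma}
\begin{proof}
Let $\mathcal A_u$ be the average over $t\in[0,1]$ of the right translations by $\exp(tu)$. It is a contraction on $L^p$ and on finite measures. In the sense of distributions,
\[
\Delta_{\exp u}f-\langle v,u\rangle=\mathcal A_u\langle\mu,u\rangle+\langle\mathcal A_uv-v,u\rangle .
\]
The last term is $o(|u|)$ in $L^p$, which gives the upper bound. If $u_n\to0$ and $u_n/|u_n|\to e$, then $|u_n|^{-1}\mathcal A_{u_n}\langle\mu,u_n\rangle\to\langle\mu,e\rangle$ as distributions. The lower bound follows from the lower semicontinuity of the norm and the compactness of the unit sphere.
\end{proof}

\begin{lemma}\label{smooth}
Assume {\rm(M$_\infty$)}. If $g\in C^\infty(\G)$ and $K\subset\G$ is compact, then as $\eps\to0$
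\[
\Big(\int_K\Theta_\eps(\nabla_\G g)\Big)^{1/p}\le I^*_{\eps,p}(g)^{1/p}+o(1).
\]
\end{lemma}
\begin{proof}
By \eqref{P4}, the region $\{N>1\}$ contributes $o(1)$ to the left-hand side. For $x\in K$ and $N(h)\le1$, Taylor's formula gives $|\Delta_hg(x)-\langle\nabla_\G g(x),\pi(h)\rangle|\le CN(h)^2$. By Minkowski's inequality it remains to note that $\int_{\{N\le1\}}N^p\rho_\eps\le\sum_{i\ge0}2^{-ip}M_{\eps,i}$. This tends to zero by \eqref{P4} and (M$_\infty$).
\end{proof}

\begin{lemma}\label{baire}
Suppose that $\limsup_{\eps\to0}I^*_{\eps,p}(f)<\infty$ for every $f\in W^{1,p}_\G(\G)$. Then there are $C$ and $\eps_0>0$ such that
\begin{equation}\label{uniform}
I^*_{\eps,p}(f)\le C\|f\|^p_{W^{1,p}_\G}\quad\text{for all }f\in W^{1,p}_\G(\G)\text{ and }\eps<\eps_0 .
\end{equation}
\end{lemma}
\begin{proof}
The sets $\{f:I^*_{\eps,p}(f)\le n\text{ for all }\eps<1/n\}$ are convex and symmetric, and they are closed by Fatou's lemma. They cover $W^{1,p}_\G(\G)$. By Baire's theorem, one of them contains a ball centred at $0$.
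\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1}: \textit{Proof of \eqref{limit}.}
Let $q<\infty$ be such that $q/p$ is the conjugate exponent of $\kappa$. Thus $q=\max\{p,2\}$ if $p>1$. If $p=1$, then $q=2$ for hypergenerated groups and $q=2k$ otherwise.

Write $h=\exp(\pi(h))\cdot z(h)$. Then $z(h)\in[\G,\G]$, $N(z(h))\le CN(h)$ and
\begin{equation}\label{split}
\|\Delta_hf-\Delta_{\exp\pi(h)}f\|_p=\|\Delta_{z(h)}f\|_p .
\end{equation}
By Theorem \ref{vertical} or Proposition \ref{pbig}, the numbers
\[
a_i:=\sup\big\{\|\Delta_{z(h)}f\|_p/N(h):\ 2^{-i-1}<N(h)\le2^{-i}\big\},\qquad i\in\Z,
\]
belong to $\ell^q$. By \eqref{P4} and H\"older's inequality, for every $n\ge0$,
\[
\limsup_{\eps\to0}\int_\G\frac{\|\Delta_{z(h)}f\|_p^p}{N(h)^p}\rho_\eps(h)\,dh\le\limsup_{\eps\to0}\sum_{i\ge n}a_i^pM_{\eps,i}\le C\Big(\sum_{i\ge n}a_i^q\Big)^{p/q}.
\]
So the left-hand side is zero. Let $\mu:=D_\G f-v$. By Lemma \ref{horizontal}, \eqref{transl} and \eqref{split},
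\[
\big|\,\|\Delta_hf-\langle v,\pi(h)\rangle\|_p-\|\langle\mu,\pi(h)\rangle\|_p\big|\le\eta(h)|\pi(h)|+\|\Delta_{z(h)}f\|_p,
\]
where $\eta$ is bounded and $\eta(h)\to0$ as $h\to0$. By \eqref{H}, the integrals $\int|\pi|^pN^{-p}\rho_\eps$ are bounded for small $\eps$. Together with \eqref{P4}, this gives $\int\eta^p|\pi|^pN^{-p}\rho_\eps\to0$. Minkowski's inequality in $L^p(N^{-p}\rho_\eps\,dh)$ and Fubini's theorem now yield
\[
R_{\eps,p}(f,v)^{1/p}-\Big(\int_\G\Theta_\eps(\mu)\Big)^{1/p}\longrightarrow0 .
\]
The second term is bounded for small $\eps$, so \eqref{limit} follows. Taking $v=0$ shows that $\limsup_{\eps\to0} I^*_{\eps,p}(f)<\infty$ for $f\in\Sob^p$.

\smallskip\noindent\textbf{Step 2}: \textit{End of the proof of (i).}
For small $\eps$ the functions $\Theta_\eps^{1/p}$ are equi-Lipschitz seminorms on $\R^m$. By \eqref{H} and compactness, $\Theta_\eps(v)\ge c|v|^p$ for all $v$ and all small $\eps$. Let $f\in L^p(\G)$ satisfy $\liminf_{\eps\to0} I^*_{\eps,p}(f)<\infty$. For a probability density $\phi\in C_c^\infty(\G)$, the function $g:=\phi*f$ is smooth and $\Delta_hg=\phi*\Delta_hf$. Hence $I^*_{\eps,p}(g)\le I^*_{\eps,p}(f)$. By Lemma \ref{smooth},
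\[
c\,\|\nabla_\G g\|_p^p\le\liminf_{\eps\to0}I^*_{\eps,p}(f).
\]
Letting $\phi$ run through an approximation to the identity, we get $f\in\Sob^p$.

\smallskip\noindent\textbf{Step 3}: \textit{Necessity of the condition on the masses.}
Suppose that $(\rho_\eps)_\eps$ characterizes $\Sob^p$, so that \eqref{uniform} holds. Apply it to the random function of Lemma \ref{roundbumps} and take expectations. This gives $\sum_is_i^pM_{\eps,i}\le C$ whenever $\sum s_i^2\le1$ and $\eps<\eps_0$. By duality, (M$_\infty$) holds if $p\ge2$, and (M$_{2/(2-p)}$) holds if $1\le p<2$. The case $\G=\hh^1$, $p=1$ is completed in Step 5.

\smallskip\noindent\textbf{Step 4}: \textit{Necessity of \eqref{H}.}
The upper bound follows from Lemma \ref{smooth}, applied to a function $g\in C^\infty_c(\G)$ that equals $\langle v,\pi(\cdot)\rangle$ on a ball.

Suppose that $\Theta_{\eps_n}(v)\to0$ for some $v\ne0$ and $\eps_n\to0$. We may assume $\eps_n<\eps_0$ and $\Theta_{\eps_n}(v)<\infty$. Fix a nonzero $\chi\in C^\infty_c(\G)$, and put $g_\lambda(x):=\lambda^{-1}\chi(x)\sin(\lambda\langle v,\pi(x)\rangle)$. As $\lambda\to\infty$ we have $\|g_\lambda\|_p\to0$, while $\|\nabla_\G g_\lambda\|_p$ stays away from zero. Since $\pi$ is a homomorphism,
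\[
I^*_{\eps_n,p}(g_\lambda)\le C\int_\G\frac{\min\{\lambda^{-1},|\langle v,\pi(h)\rangle|\}^p}{N(h)^p}\rho_{\eps_n}(h)\,dh+C\lambda^{-p}I^*_{\eps_n,p}(\chi).
\]
The integral is at most $\Theta_{\eps_n}(v)$, and for fixed $n$ it tends to zero as $\lambda\to\infty$. Hence $\sup_nI^*_{\eps_n,p}(g_\lambda)\to0$. Choose $\lambda_l\to\infty$ with $\|g_{\lambda_l}\|_p+\sup_nI^*_{\eps_n,p}(g_{\lambda_l})^{1/p}\le2^{-l}$ for $l\geq1$. Let $f$ be a sum of left translates of the $g_{\lambda_l}$ with disjoint supports. Then $f\in L^p(\G)\setminus\Sob^p$ and $I^*_{\eps_n,p}(f)\le1$ for all $n$, a contradiction.

\smallskip\noindent\textbf{Step 5}: \textit{The case $\G=\hh^1$, $p=1$.}
Take $f$ from Proposition \ref{longbumps}, with $j=2$, $d=1$ and $N(z_1)=1$. Every nonzero $z\in[\G,\G]$ equals $\delta_{N(z)}z_1^{\pm1}$, and $\|\Delta_{z^{-1}}f\|_1=\|\Delta_zf\|_1$. We claim that
\[
c\,t_i^{1/2}r_i\le\E\|\Delta_hf\|_1+C|\pi(h)|\quad\text{whenever }r_i/2<N(h)\le r_i .
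\]
If $N(\exp\pi(h))>r_i/4$, this is clear. Otherwise $r_i/4\le N(z(h))\le2r_i$, and the claim follows from Proposition \ref{longbumps}, \eqref{split} and \eqref{transl}.

Choose $r_0=2^{-a}$ with $a\in\{0,\dots,L-1\}$. Integrate the claim against $\rho_\eps/N$ and sum over $i$. By \eqref{uniform} and \eqref{H}, for small $\eps$ we get $\sum_{i}t_i^{1/2}M_{\eps,a+Li}\le C$ for all admissible sequences. Lemma \ref{envelope} with $\beta=1/2$ bounds $(M_{\eps,i})_{i\ge L}$ in $\ell^{4/3}$. The first $L$ terms are bounded by Step 3. So (M$_{4/3}$) holds, and (ii) is proved.

\smallskip\noindent\textbf{Step 6}: \textit{Proof of (iii).}
We may assume $\tilde\kappa<\infty$. Let $g_n$ be as in \eqref{extremal}, with $j=k$ and $r_0=1/n$. Around each point $z=\delta_{r_i}z_l$ choose a ball $U_{i,l}$ so small that, for $h\in U_{i,l}$,
\[
\tfrac12N(z)\le N(h)\le2N(z),\qquad|\pi(h)|\le n^{-2}N(h),\qquad\|\Delta_hg_n\|_1\ge\tfrac12\|\Delta_zg_n\|_1 .
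\]
For $\eps=1/n$ define
\[
\rho_\eps:=\frac{\chi_{B(\eps)}}{|B(\eps)|}+n^{-1/\tilde\kappa}\sum_{i=1}^n\sum_{l=1}^d\frac{\chi_{U_{i,l}}}{|U_{i,l}|}.
\]
The supports shrink to $0$, so \eqref{P4} holds. The first term contributes to $\Theta_\eps$ a norm independent of $\eps$, and the second contributes at most $d|v|/n$. So \eqref{H} holds. Each dyadic annulus meets a bounded number of the balls $U_{i,l}$, which gives (M$_{\tilde\kappa}$). On the other hand,
\[
I^*_{1/n,1}(g_n)\ge c\,n^{1-1/(2k)-1/\tilde\kappa}\longrightarrow\infty .
\]
Thus \eqref{uniform} fails, and Lemma \ref{baire} provides the required function $f$.
\end{proof}

\begin{remark}
The kernels of Step 6 with $\kappa$ in place of $\tilde\kappa$ satisfy the assumptions of Theorem \ref{main}(i), although their mass tends to infinity. Also, under those assumptions, a function $f\in L^p(\G)$ satisfies $R_{\eps,p}(f,v)\to0$ if and only if $f\in W^{1,p}_\G(\G)$ and $v=\nabla_\G f$. Indeed, a bound on $R_{\eps,p}(f,v)$ gives a bound on $I^*_{\eps,p}(f)$ by \eqref{H}, and then \eqref{limit} applies. So the characterization by Taylor approximation in \cite[Theorem 1.2]{SZ} extends to these kernels as well.
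\end{remark}

\noindent\textbf{Some consequences.} We first return to radial mollifiers.

\begin{proof}[Proof of Corollary \ref{davila}]
Let $\Psi$ be a bounded Borel function that is invariant under dilations. By polar coordinates, (P2) and (P3), we have $\int_\G\Psi\rho_\eps=\fint_{B(1)}\Psi$. The function $|\nabla_\G N|$, set equal to zero where $N$ is not Pansu differentiable, is of this kind, and it is positive on a set of positive measure. Hence the horizontal moments of $\rho_\eps$ and $|\nabla_\G N|\rho_\eps$ are $\Theta$ and $\widetilde\Theta$, and both are norms. Both families therefore satisfy \eqref{P4}, \eqref{H} and (M$_1$). Apply Theorem \ref{main}(i) with $v=0$ and with $v=\nabla^{\rm ac}_\G f$.
\end{proof}

A non-abelian Carnot group admits no bilipschitz embedding into $L^1$ \cite{EGLNN}. By the argument used in \cite{NY1,NY2}, Theorem \ref{vertical} makes this quantitative. The exponent $1/4$ below cannot be improved in $\hh^1$, by \cite{NY2}.

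\begin{corollary}
Let $R\ge2$, and let $Y$ be a maximal $1$-separated subset of $B_c(R)$ for the Carnot--Carath\'eodory distance $d_c$. Suppose that $\iota:Y\to L^1(0,1)$ satisfies
\[
d_c(y,y')\le\|\iota(y)-\iota(y')\|_1\le D\,d_c(y,y')\quad\text{for all }y,y'\in Y.
\]
Then $D\ge c(\G)(\log R)^{1/4}$.
\end{corollary}
\begin{proof}
We may assume that $\iota$ vanishes at some point. For $x\in B_c(R)$, let $\Psi(x)$ be the average of the $\iota(y)$ with weights $(2-d_c(x,y))_+$. Then $\|\Psi\|_1\le2DR$, and the horizontal derivatives of $\Psi$ have norm at most $CD$. Moreover $\|\Psi(x)-\iota(y)\|_1\le3D$ if $d_c(x,y)\le1$.

Let $\chi$ be a $(4/R)$-Lipschitz cut-off function with support in $B_c(R)$, equal to $1$ on $B_c(R/2)$. Fix $z\in\Sigma_2$ with $\|z\|_c=1$. Apply Theorem \ref{vertical} with $j=2$ to the functions $x\mapsto\chi(x)\Psi(x)(s)$ and integrate in $s\in(0,1)$. By Minkowski's inequality,
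\[
\bigg(\int_0^{R/4}\Big(\fint_{B_c(R/4)}\frac{\|\Psi(x\cdot\delta_rz)-\Psi(x)\|_1}{r}\,dx\Big)^4\frac{dr}r\bigg)^{1/4}\le CD .
\]
For $16D\le r\le R/4$ the numerator is at least $r-2-6D\ge r/2$. Hence $\log(R/(64D))\le CD^4$. Since $D\ge1$, the conclusion follows.
\end{proof}

\end{document}
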